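# A solution of the corona problem for flows and for the big disc

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the corona theorem for the bounded generalized analytic functions on the Arens–Singer big disc, and in particular for the bounded holomorphic almost periodic functions on a half-plane. This is a case of a criterion for solving the Bezout equation over an arbitrary flow on a compact space. We also construct smooth minimal flows on tori for which the corona theorem fails and the corona contains an open polydisc. The proofs use spectral subspaces, weak* duality and subharmonic support functions.

## 1. Introduction

Carleson's corona theorem [7] states that the unit disc $\mathbf D$ is dense in the maximal ideal space of $H^\infty(\mathbf D)$. Equivalently, if $f_1,\dots,f_n\in H^\infty(\mathbf D)$ and $\sum|f_j|$ is bounded away from zero, then $\sum f_jg_j=1$ for some $g_j\in H^\infty(\mathbf D)$. Six years earlier, Arens and Singer [2] had introduced a function theory in which the exponents $0,1,2,\dots$ are replaced by the nonnegative elements of a subgroup $\Gamma$ of $\mathbb R$. Their generalized analytic functions live on the *big disc*, a cone over the compact dual group of $\Gamma$. For $\Gamma=\mathbb R$, the bounded ones form the algebra $H^\infty_{ap}$ of bounded holomorphic functions on the upper half-plane that are Bohr almost periodic on every horizontal line (see [1] for recent work on this algebra).

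Forelli [8] extended analyticity to an arbitrary flow on a compact space $X$. A half-plane is attached to each orbit. This gives an algebra $H^\infty(X)$ of bounded continuous functions that are holomorphic on these half-planes, and a subalgebra $A(X)$ of functions with continuous boundary values. He proved in [9] that $A(X)$ is a maximal closed subalgebra of $C(X)$ when the flow is minimal and nontrivial. For flows with a unique invariant probability measure, Muhly showed that $A(X)$ is a Dirichlet algebra [14] and described its maximal ideal space [15]. Tanaka studied the relation between flows and Carleson's theorem [17], [18]. In [18] he answered a question of Forelli by finding, inside the maximal ideal space of $H^\infty(\mathbf D)$, a minimal flow whose algebra is not Dirichlet.

Corona theorems are known for algebras on either side of the algebra of bounded functions on the big disc. For functions with continuous boundary values the theorem goes back to [2]; see also Böttcher [5] and, for semi-almost periodic functions, Brudnyi and Kinzebulatov [6]. For $\Gamma\subset\mathbb Q$, Tonev and Grigoryan treated inductive limits of copies of $H^\infty(\mathbf D)$ [19], [13]. In the other direction, Xia [20] solved the corona problem in the ergodic Hardy spaces, whose elements need only be measurable across the orbits. When $\Gamma$ is dense, Poisson integration along orbits does not make a measurable function continuous. To our knowledge, the problem for the algebra of all bounded generalized analytic functions has remained open.

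We show that, for every flow, the only additional obstruction to the Bezout equation comes from the multiplicative invariant measures (Condition 4.1 and Theorem 4.9). The obstruction is absent when there are finitely many ergodic measures, so the corona theorem holds on every big disc. For example, if $f_1,\dots,f_n\in H^\infty_{ap}$ and $\delta^2\le\sum|f_j|^2\le1$, then there are $g_1,\dots,g_n\in H^\infty_{ap}$ with
$$\sum f_jg_j=1,\qquad \Big(\sum|g_j|^2\Big)^{1/2}\le 23\,\delta^{-4}.$$
The obstruction does occur, already for a smooth minimal flow on the four-dimensional torus. The same construction in dimension three gives a minimal flow with a Dirichlet algebra and infinitely many ergodic measures, so the converse of Muhly's theorem is false.

Section 2 contains the definitions and the facts about invariant measures that we need. The examples are constructed in Section 3. In Section 4 we prove the criterion, by lowering a solution from one height to the next with corrections taken, up to small errors, from higher and higher spectral subspaces.

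## 2. Notations and preliminary results

Throughout, $X$ is a compact Hausdorff space with a jointly continuous action $(x,t)\mapsto x+t$ of $\mathbb R$. Measures are Radon measures, and $\mathbf T$ is the unit circle. For $a,b\in\mathbb C^n$ we write $a\cdot b=\sum a_jb_j$, $\langle a,b\rangle=a\cdot\bar b$ and $|a|=\langle a,a\rangle^{1/2}$. The supremum of $|u|$ is denoted by $\|u\|$. An $n$-tuple $f$ in an algebra is *unimodular* if $f\cdot g=1$ for some $n$-tuple $g$ in that algebra.

The *spectrum* of $v\in L^\infty(\mathbb R)$ is the support of its Fourier transform, normalized so that $e^{i\lambda t}$ has spectrum $\{\lambda\}$. It lies in $[\lambda,\infty)$ exactly when $v\in e^{i\lambda t}H^\infty(\mathbb R)$. We use the basic theory of Hardy spaces on the half-plane [12]. In particular, $H^\infty(\mathbb R)$ is weak* closed and its preannihilator in $L^1(\mathbb R)$ is $H^1(\mathbb R)$.

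**2.1. Definition** ([8], [3]). *For $\lambda\ge0$, the spectral subspace $A_\lambda$ consists of all $u\in C(X)$ such that $t\mapsto u(x+t)$ has spectrum in $[\lambda,\infty)$ for every $x$. We put $A=A(X)=A_0$, and denote by $I$ the norm closure of $\bigcup_{\lambda>0}A_\lambda$.*

For $k\in L^1(\mathbb R)$ let $(k*u)(x)=\int k(t)u(x-t)\,dt$. For $y>0$ put $P_yu=p_y*u$, where $p_y(t)=y/(\pi(t^2+y^2))$. Let $m_{x,y}$ be the probability measure $u\mapsto P_yu(x)$. Working on each orbit, one sees that $A$ is a closed algebra, $I$ is an ideal of $A$, $P_y$ is a homomorphism of $A$ into itself, and
$$\|P_yu\|\le e^{-\lambda y}\|u\|\qquad(u\in A_\lambda^n).\tag{1}$$
Consequently $\|P_yu\|\to0$ as $y\to\infty$ for $u\in I$. Also $\|P_yu-u\|\to0$ as $y\to0$ for every $u\in C(X)$.

**2.2. Definition.** *$H^\infty(X)$ is the algebra of bounded continuous functions $f$ on $X\times(0,\infty)$ such that $t+iy\mapsto f(x+t,y)$ is holomorphic for every $x$. We write $f^y=f(\cdot,y)$.*

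Thus $f^y\in A$ and $P_sf^y=f^{y+s}$. We regard $A$ as a subalgebra of $H^\infty(X)$ by setting $u(x,y)=P_yu(x)$. The *corona* of either algebra is the set of its characters that are not limits of evaluations at points of $X\times(0,\infty)$.

**2.3. Remark.** Let $G$ be the dual of a nonzero subgroup $\Gamma$ of $\mathbb R$, taken with the discrete topology. Write $\chi_a$ for the character of $G$ given by $a\in\Gamma$. The formula $\chi_a(x+t)=e^{iat}\chi_a(x)$ defines a minimal, uniquely ergodic flow, and $A(G)$ is the closed span of the $\chi_a$ with $a\ge0$. The open big disc is $G\times(0,\infty]$ with $G\times\{\infty\}$ collapsed to a point. It follows that $H^\infty(G)$ consists of the bounded functions on the open big disc that are locally uniform limits of finite sums $\sum_{a\ge0}c_a\chi_a(x)e^{-ay}$. These are the bounded generalized analytic functions. For $\Gamma=\mathbb R$, restriction to the half-plane over the identity identifies $H^\infty(G)$ with $H^\infty_{ap}$.

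The next two lemmas are standard (cf. [8], [14]). We include their short proofs.

**2.4. Lemma.** *A real measure on $X$ annihilates $I$ if and only if it is invariant.*

**Proof.** If $\mu$ is invariant and $u\in I$, then $\mu(u)=\mu(P_yu)\to0$. Conversely, suppose that $\mu$ annihilates $I$. Let $u\in C(X)$ and put $b(t)=\int u(x+t)\,d\mu(x)$. If $\hat k$ is smooth with compact support in $(0,\infty)$, then $k*u$ and its translates lie in $I$, so $k*b=0$. Since $\mu$ is real, conjugation gives the same conclusion for $(-\infty,0)$. Hence the bounded function $b$ has spectrum in $\{0\}$, and is constant. ∎

Let $M_\infty$ be the compact set of characters of $A$ that vanish on $I$. Every character of $A$ is represented by a probability measure on $X$. By Lemma 2.4, $M_\infty$ therefore consists of the characters represented by invariant probability measures. Each $\varphi\in M_\infty$ extends to a character of $H^\infty(X)$ by $\varphi(f)=\varphi(f^y)$, a value independent of $y$. In this way we also regard $M_\infty$ as a compact set of characters of $H^\infty(X)$.

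**2.5. Lemma.**

*i) Every weak\* cluster point of measures $m_{x,y}$ with $y\to\infty$ (and $x$ varying arbitrarily) is invariant and is multiplicative on $A$.*

*ii) Every ergodic probability measure is such a cluster point.*

*iii) If $\mu$ is the only invariant probability measure, then $P_yu\to\mu(u)$ uniformly as $y\to\infty$, for every $u\in C(X)$.*

**Proof.** Each $m_{x,y}$ is multiplicative on $A$, and $\|p_y(\cdot+t)-p_y\|_1\to0$ for fixed $t$. This gives i), and iii) follows by compactness. If $\mu$ is ergodic, the spectral theorem gives $P_yu\to\mu(u)$ in $L^2(\mu)$. So, given finitely many functions $u$, for each large $y$ there is a point $x$ at which all the numbers $|P_yu(x)-\mu(u)|$ are small. This is ii). ∎

**2.6. Lemma.** *If $f\in A^n$ and $\varphi(f)\ne0$ for every $\varphi\in M_\infty$, then $P_yf$ is unimodular in $A$ for all large $y$.*

**Proof.** The maximal ideal space of $A/I$ is $M_\infty$. Hence $f\cdot g=1+u$ for some $g\in A^n$ and $u\in I$. Then $P_yf\cdot P_yg=1+P_yu$, which is invertible in $A$ once $\|P_yu\|<1$. ∎

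## 3. Minimal flows associated with Blaschke products

The flows in this section are skew products of the kind introduced by Furstenberg [10], with cocycles made from Blaschke products. Averaging over the fibres to obstruct a Bezout equation is an idea that also appears in Cole's counterexample for Riemann surfaces (see [11]).

Fix $n\ge1$ and a Liouville number $\alpha$. Let $\mathbb R$ act on $\mathbf T^2$ by $\zeta+t=(e^{it}\zeta_1,e^{i\alpha t}\zeta_2)$. Choose inductively characters $\chi_k(\zeta)=\zeta_1^{p_k}\zeta_2^{q_k}$, $k\ge1$, such that the numbers
$$\lambda_k=p_k+q_k\alpha,\qquad N_k=|p_k|+|q_k|,\qquad y_k=2^{-k}/\lambda_k$$
satisfy
$$0<\lambda_k\le(4^kN_k)^{-k},\qquad y_{k+1}\ge4^{k+1}y_k.\tag{2}$$
Distinct subsets of $\mathbb N$ give distinct sums of the $\lambda_k$, and every infinite set has uncountably many infinite subsets. We can therefore choose, one after another, disjoint infinite sets $I_1,\dots,I_n\subset\mathbb N$ such that $1,\alpha,\sigma_1,\dots,\sigma_n$ are rationally independent, where $\sigma_j=\sum_{k\in I_j}\lambda_k$. Put
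$$a_k=\exp(-2^{-k}),\qquad b_k(z)=\frac{a_k-z}{1-a_kz},\qquad Q_k(z)=\frac{1-a_k^2}{|1-a_kz|^2}.$$
On $\mathbf T$, the function $Q_k$ is the angular derivative of $\arg b_k$, and it has mean $1$. The $C^r$ norm of $Q_k\circ\chi_k$ is at most $C_rN_k^r2^{k(r+1)}$. By (2), the function
$$\omega_j=\sum_{k\in I_j}\lambda_k\,Q_k\circ\chi_k$$
is smooth on $\mathbf T^2$, with mean $\sigma_j$.

**3.1. Definition.** *$X_n$ is the torus $\mathbf T^2\times\mathbf T^n$ with the smooth flow*
$$(\zeta,w)+t=\Big(\zeta+t,\ \Big(w_j\exp\Big(i\int_0^t\omega_j(\zeta+s)\,ds\Big)\Big)_{j=1}^n\Big).$$

The rotations $\tau(\zeta,w)=(\zeta,\tau w)$, $\tau\in\mathbf T^n$, commute with the flow. For the rest of this section $A=A(X_n)$.

**3.2. Lemma.** *The flow $X_n$ is minimal.*

**Proof.** Let $Z$ be a minimal subset, and let $H$ be the closed group $\{\tau:\tau Z=Z\}$. The set $Z$ projects onto $\mathbf T^2$. Two minimal sets that meet are equal, so the fibres of $Z$ are cosets of $H$.

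Suppose that $H\ne\mathbf T^n$, and choose $m\in\mathbb Z^n\setminus\{0\}$ with $\tau^m=1$ on $H$. Then $w^m=h(\zeta)$ on $Z$ for a continuous function $h:\mathbf T^2\to\mathbf T$. Write $h=\zeta_1^p\zeta_2^qe^{i\psi}$ with $\psi$ real and continuous. Comparing the mean rates of growth of the two arguments along an orbit in $Z$, we obtain $\sum m_j\sigma_j=p+q\alpha$. This contradicts the choice of the $I_j$. Hence $Z=X_n$. ∎

Put $c_j=\prod_{k\in I_j}a_k>0$ and $W_j(\zeta,w)=w_j/c_j$. Let $\varepsilon_l=3l2^{-l}$. For $y>0$, let $l(y)$ be an index $l$ that minimizes $|\log(y/y_l)|$.

**3.3. Lemma.** *Each $W_j$ belongs to $A$. For $x=(\zeta,w)$, $y>0$ and $l=l(y)$:*

*i) $|W_j(x,y)|\ge e^{-\varepsilon_l}$ if $l\notin I_j$.*

*ii) $|W_j(x,y)|\ge e^{-\varepsilon_l}\,|y-y_l|/(y+y_l)$ if $l\in I_j$.*

*iii) $W_j(x,y_l)=0$ if $l\in I_j$ and $\chi_l(\zeta)=1$.*

**Proof.** By the definition of the flow,
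$$W_j(x+t)=W_j(x)\prod_{k\in I_j}\frac{b_k(\chi_k(\zeta)e^{i\lambda_kt})}{b_k(\chi_k(\zeta))}.$$
The partial products lie in $H^\infty(\mathbb R)$, have modulus one and converge pointwise. By dominated convergence $W_j\in A$, and
$$|W_j(x,y)|=\prod_{k\in I_j}a_k^{-1}\,\big|b_k(\chi_k(\zeta)e^{-\lambda_ky})\big|.$$
This gives iii). Put $\rho=\lambda_ky_k=2^{-k}$ and $s=\lambda_ky$. For $|z|=e^{-s}$, the concavity of $t\mapsto1-e^{-t}$ gives
$$|b_k(z)|\ge\frac{|e^{-\rho}-e^{-s}|}{1-e^{-\rho-s}}\ge a_k\frac{1-e^{-|\rho-s|}}{1-e^{-\rho-s}}\ge a_k\frac{|y-y_k|}{y+y_k}.$$

For $k\ne l$ we have $|\log(y/y_k)|\ge\frac12|\log(y_l/y_k)|$. So, by (2),
$$r_k:=\min(y/y_k,\,y_k/y)\le2^{-\max(k,l)}\le\tfrac14.$$
Hence $|y-y_k|/(y+y_k)=(1-r_k)/(1+r_k)\ge e^{-3r_k}$, and $\sum_{k\ne l}r_k\le l2^{-l}$. Parts i) and ii) follow. ∎

We now find the invariant measures. Haar measure $d\zeta$ is multiplicative on $A(\mathbf T^2)$, and $b_k\circ\chi_k$ has mean $a_k$. Thus, for finite $S\subset\mathbb N$,
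$$\Big\|1-\prod_{k\in S}b_k\circ\chi_k\Big\|_2^2=2-2\prod_{k\in S}a_k.$$
It follows that $\prod_{k\in I_j}b_k\circ\chi_k$ converges in $L^2$ to a Borel function $B_j:\mathbf T^2\to\mathbf T$ with mean $c_j$. For each $t$,
$$B_j(\zeta+t)=B_j(\zeta)\exp\Big(i\int_0^t\omega_j(\zeta+s)\,ds\Big)\quad\text{a.e.}\tag{3}$$
Put $B=(B_1,\dots,B_n)$. For $u\in\mathbf T^n$, let $\mu_u$ be the image of $d\zeta$ under $\zeta\mapsto(\zeta,uB(\zeta))$.

**3.4. Lemma.** *Each $\mu_u$ is invariant and ergodic. Every invariant probability measure equals $\int\mu_u\,d\nu(u)$ for a unique probability measure $\nu$ on $\mathbf T^n$.*

**Proof.** By (3), $\mu_u$ is invariant, and $(X_n,\mu_u)$ is isomorphic to the ergodic flow on $\mathbf T^2$. Any invariant probability measure $\mu$ projects to $d\zeta$. So the function $U=w\overline{B(\zeta)}$ is invariant $\mu$-almost everywhere, again by (3). A nontrivial character $\chi$ of $\mathbf T^2$ has nonzero frequency, so invariance gives $\int\chi U^m\,d\mu=0$ for every $m\in\mathbb Z^n$. Hence $(\zeta,U)$ has distribution $d\zeta\times\nu$, where $\nu$ is the distribution of $U$. This proves existence and uniqueness. ∎

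For $F\in C(X_n)$ put $F^\sharp(u)=\mu_u(F)$. This is a continuous function on $\mathbf T^n$, and $W_j^\sharp(u)=u_j$. By Lemma 2.5, the map $F\mapsto F^\sharp$ is multiplicative on $A$.

**3.5. Theorem.**

*i) For $F\in A$, the function $F^\sharp$ belongs to the polydisc algebra. The characters $\varphi_a(F)=F^\sharp(a)$ give a homeomorphism $a\mapsto\varphi_a$ of $\overline{\mathbf D}^n$ onto $M_\infty$.*

*ii) The character $\varphi_a$ lies in the corona of $A$ if and only if at least two coordinates of $a$ have modulus less than one.*

*iii) The algebra $A$ is Dirichlet if $n=1$, and is not logmodular if $n\ge2$.*

**Proof.** For each $l$ fix a point $x_l=(\zeta,w)$ with $\chi_l(\zeta)=1$.

i) Let $m\in\mathbb Z^n$ have $m_j<0$, and let $\gamma$ be the $m$-th Fourier coefficient of $F^\sharp$. The function $F_m(x)=\int_{\mathbf T^n}F(\tau x)\tau^{-m}\,d\tau$ belongs to $A$, and $F_m^\sharp(u)=\gamma u^m$. Write $m=m^+-m^-$, with $m^+$ and $m^-$ the positive and negative parts, and put
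$$E=W^{m^-}F_m-\gamma W^{m^+}\in A.$$
Then $E^\sharp=0$, so every invariant probability measure annihilates $E$, by Lemma 3.4.

Let $\mu$ be a cluster point of $m_{x_l,y_l}$ as $l\to\infty$ in $I_j$. It is invariant and multiplicative on $A$. By Lemma 3.3, $\mu(W_j)=0$ and $|\mu(W_i)|\ge1$ for $i\ne j$. Since $m_j^->0$ and $m_j^+=0$, the equation $\mu(E)=0$ forces $\gamma=0$. Hence $F^\sharp$ is in the polydisc algebra.

If $\nu$ is a probability measure on $\mathbf T^n$ representing $a$, then the invariant measure $\int\mu_u\,d\nu(u)$ represents $\varphi_a$. So $\varphi_a\in M_\infty$. Conversely, let $\varphi\in M_\infty$ be represented by $\int\mu_u\,d\nu(u)$, and put $a=\varphi(W)$. Then $a\in\overline{\mathbf D}^n$, and $\int u^m\,d\nu=a^m$ for all nonnegative multi-indices $m$. Hence $\varphi=\varphi_a$. The map $a\mapsto\varphi_a$ is continuous and injective, which completes i).

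ii) Suppose that $\varphi_a$ is a limit of evaluations at points $(x,y)$. The coordinate function $\zeta_1$ lies in $I$ and has modulus $e^{-y}$ at $(x,y)$, so $y\to\infty$. By Lemma 3.3 i), at most one coordinate of $a$ has modulus less than one.

Conversely, fix $j$ and $r\in[0,1)$. For $l\in I_j$ and $y_l\le y\le2^ly_l$ we have $l(y)=l$. By Lemma 3.3 ii), iii) and continuity, for large $l$ there is such a $y$ with $|W_j(x_l,y)|=r$. A cluster point of these evaluations is a character $\varphi_a$ with $|a_j|=r$ and $|a_i|=1$ for $i\ne j$. Applying the rotations $\tau$ and taking the closure gives every $a$ with at most one coordinate in $\mathbf D$.

iii) Let $n=1$. A real measure annihilating $A$ is invariant by Lemma 2.4, and so are its positive and negative parts. It therefore equals $\int\mu_u\,d\nu(u)$ for a real measure $\nu$. Testing on the powers of $W_1$ gives $\int u^m\,d\nu=0$ for $m\ge0$, so $\nu=0$. Thus $A$ is Dirichlet.

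If $n\ge2$, the Haar measures of $\mathbf T^n$ and of its diagonal circle yield different representing measures for $\varphi_0$. This is impossible for a logmodular algebra [12, Chapter V]. ∎

In concrete terms, for $n\ge2$ we have $|W_1|+|W_2|\ge e^{-3/2}$ on $X_n\times(0,\infty)$, yet $\varphi_0(W_1)=\varphi_0(W_2)=0$. So $(W_1,W_2)$ is not unimodular, even in $H^\infty(X_n)$.

## 4. The corona of the algebras of analytic functions associated with a flow

We return to an arbitrary flow $X$. We shall prove that the following condition characterizes the unimodular tuples $f\in H^\infty(X)^n$.

**4.1. Corona Condition.**

*a) $\inf|f|>0$ on $X\times(0,\infty)$.*

*b) $\varphi(f)\ne0$ for every $\varphi\in M_\infty$.*

The first step is to confine the solution to a convex set that depends only on the value of $f$. This idea comes from the proofs of Carleson's theorem by Berndtsson and Ransford [4] and Słodkowski [16]. The estimate in Lemma 4.3 is a pointwise form of those in Wolff's proof (see [12, Chapter VIII]).

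**4.2. Notation.** *Fix $0<\delta\le1$ and put $R_*=4\delta^{-4}$. For $R\ge R_*$ and $p\in\mathbb C^n$ with $\delta\le|p|\le1$, let $c(p)=\bar p/|p|^2$ and*
$$K_R(p)=\{g\in\mathbb C^n:\ p\cdot g=1,\ |g-c(p)|\le R|p|e^{|p|^2}\}.$$

This compact convex set lies in the ball of radius $M_R=\delta^{-1}+eR$. Write $k\wedge p=(k_ip_j-k_jp_i)_{i<j}$. The component of $k$ orthogonal to $p$ has length $|k\wedge p|/|p|$, so the support function of $K_R(p)$ is
$$s_R(k,p):=\max_{g\in K_R(p)}\operatorname{Re}k\cdot g=\operatorname{Re}\frac{\langle k,p\rangle}{|p|^2}+R\,e^{|p|^2}|k\wedge p|.$$
In particular, $K_R(p)$ depends continuously on $p$ in the Hausdorff metric.

**4.3. Lemma.** *If $k$ and $p$ are holomorphic $\mathbb C^n$-valued functions on a plane domain and $\delta\le|p|\le1$, then $s_R(k,p)$ is subharmonic.*

**Proof.** Put $q=\langle k,p\rangle/|p|^2$ and $w=k\wedge p$. The Binet–Cauchy identity gives $\bar\partial q=\langle w,p'\wedge p\rangle/|p|^4$. Hence
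$$\partial\bar\partial q=\frac{\langle w',p'\wedge p\rangle}{|p|^4}-\frac{2\langle w,p'\wedge p\rangle\langle p',p\rangle}{|p|^6}.$$
Since $|p'\wedge p|^2+|\langle p',p\rangle|^2=|p'|^2|p|^2$, we obtain
$$|\partial\bar\partial q|\le\delta^{-4}\big(|w'||p'|+|w||p'|^2\big).\tag{4}$$

For $\epsilon>0$ put $N=(|w|^2+\epsilon^2)^{1/2}$ and $V=e^{|p|^2}N$. Let $a=\langle p',p\rangle$ and $b=\partial\log N=\langle w',w\rangle/(2N^2)$. Then
$$\kappa:=\partial\bar\partial\log N=\frac{|w'|^2}{2N^2}-2|b|^2\ge0,\qquad \frac{\partial\bar\partial V}{V}=|p'|^2+\kappa+|a+b|^2.$$
We have $|a|\le|p'|$ and $|a+b|^2\ge\frac13|b|^2-\frac12|a|^2$. Therefore
$$\frac{\partial\bar\partial V}{V}\ge\frac{|p'|^2}{2}+\frac{\kappa+2|b|^2}{6}=\frac{|p'|^2}{2}+\frac{|w'|^2}{12N^2}.$$
Since $V\ge N\ge|w|$, the arithmetic–geometric mean inequality gives
$$\partial\bar\partial V\ge\tfrac14\big(|w||p'|^2+|w'||p'|\big).$$
By (4) and $R\ge4\delta^{-4}$, the function $\operatorname{Re}q+RV$ is subharmonic. It converges uniformly to $s_R(k,p)$ as $\epsilon\to0$. ∎

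The next lemma lowers a solution on a single half-plane, up to a small error, by changing only its high frequencies.

**4.4. Lemma.** *Let $F$ be continuous on the closed upper half-plane and holomorphic in its interior, with values in $\mathbb C^n$ and $\delta\le|F|\le1$. Let $d,\lambda>0$ and $\lambda d\le1$. Suppose that $g\in H^\infty(\mathbb R)^n$ and $g(t)\in K_R(F(t+id))$ a.e. Then there is $v\in e^{i\lambda t}H^\infty(\mathbb R)^n$ such that*
$$\operatorname{dist}\big(g(t)+v(t),\,K_R(F(t))\big)\le12M_R\lambda d\quad\text{a.e.}$$

**Proof.** Write $M=M_R$ and $\eta=12M\lambda d$. Let $\mathcal K$ be the set of $h\in L^\infty(\mathbb R)^n$ with $\operatorname{dist}(h(t),K_R(F(t)))\le\eta$ a.e. This set is bounded, and it is defined by the inequalities
$$\operatorname{Re}\xi\cdot h(t)\le s_R(\xi,F(t))+\eta|\xi|\quad\text{a.e.},$$
where $\xi$ runs over a countable dense subset of $\mathbb C^n$. So it is convex and weak* compact.

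Suppose that $\mathcal K$ misses the weak* closed affine space $g+e^{i\lambda t}H^\infty(\mathbb R)^n$. By the Hahn–Banach theorem there is $k\in L^1(\mathbb R)^n$ of norm one that annihilates $e^{i\lambda t}H^\infty(\mathbb R)^n$ and satisfies
$$\operatorname{Re}\int k\cdot g\,dt>\sup_{h\in\mathcal K}\operatorname{Re}\int k\cdot h\,dt=\int s_R(k(t),F(t))\,dt+\eta.\tag{5}$$
The equality is obtained by maximizing pointwise. Since $e^{i\lambda t}k\in H^1(\mathbb R)^n$, the function $k$ extends holomorphically to the upper half-plane. The map $z\mapsto k(\cdot+z)$ is continuous from the closed half-plane to $L^1$, and $\|k(\cdot+z)\|_1\le e^{\lambda\operatorname{Im}z}$.

Put
$$S(y)=\int s_R\big(k(t+iy),F(t+iy)\big)\,dt\qquad(y\ge0).$$
Then $S$ is continuous and $|S(y)|\le Me^{\lambda y}$. The integrand is subharmonic by Lemma 4.3, and it is integrable on horizontal strips. Test its Laplacian against $\phi(y)\psi(t/T)$, where $\phi\in C_c^\infty(0,\infty)$ and $\psi\in C_c^\infty(\mathbb R)$ are nonnegative and $\psi(0)=1$. Letting $T\to\infty$ gives $\int S\phi''\ge0$, so $S$ is convex. Hence
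$$S(d)\le S(0)+\lambda d\,\big(S(1/\lambda)-S(0)\big)\le S(0)+4M\lambda d.\tag{6}$$

Next, using the holomorphic extension of $g$, define
$$\Phi(z)=\int k(t+z)\cdot g(t)\,dt\quad(\operatorname{Im}z\ge0),\qquad \Phi(z)=\int k(t)\cdot g(t-z)\,dt\quad(\operatorname{Im}z\le0).$$
Each expression is holomorphic in its open half-plane and continuous up to $\mathbb R$, where the two agree. So $\Phi$ is entire, and $|\Phi(z)|\le Me^{\lambda\max(\operatorname{Im}z,0)}$. Cauchy's estimate on discs of radius $1/\lambda$ gives $|\Phi'(iy)|\le e^2M\lambda\le8M\lambda$ for $0\le y\le d$.

The hypothesis on $g$ gives $\operatorname{Re}\Phi(id)\le S(d)$. Together with (6), this yields
$$\operatorname{Re}\Phi(0)\le S(d)+8M\lambda d\le S(0)+\eta,$$
which contradicts (5). ∎

These corrections are chosen separately on each orbit. Because their spectra stay away from zero, they can be replaced by a single continuous analytic function on $X$.

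**4.5. Lemma.** *Let $D:X\times\mathbb C^n\to\mathbb R$ be continuous, and convex in the second variable. Let $\lambda>0$ and $\eta<\eta'$. Suppose that there is a uniformly bounded family $v_x\in e^{i\lambda t}H^\infty(\mathbb R)^n$, $x\in X$, with $D(x+t,v_x(t))\le\eta$ for almost every $t$. Then there is $v\in A_{\lambda/2}^n$ with $D(x,v(x))\le\eta'$ for every $x$.*

**Proof.** Let $\|v_x\|\le C$ for all $x$, and put $\gamma=(\eta'-\eta)/3$. By compactness, the supremum of $|D(x+s,\xi)-D(x,\xi)|$ over $x\in X$ and $|\xi|\le C$ is bounded in $s$ and tends to zero as $s\to0$. Convolve all the $v_x$ with one sufficiently concentrated Fejér kernel. By convexity, we may then assume that they are continuous, have spectra in a common interval $[\lambda,\Lambda]$, and satisfy $D(x+t,v_x(t))\le\eta+\gamma$ for all $t$. Fix a Schwartz function $\beta$ whose Fourier transform is supported in $(\lambda/2,\infty)$ and equals $1$ near $[\lambda,\Lambda]$.

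Let $L>0$. Choose points $x_1,\dots,x_r$ and a continuous partition of unity $\psi_1,\dots,\psi_r$ on $X$ such that
$$|D(x+t,\xi)-D(x_i+t,\xi)|\le\gamma\quad\text{whenever }\psi_i(x)\ne0,\ 0\le t\le L,\ |\xi|\le C.$$
Put
$$V(x,t)=\sum_i\psi_i(x)v_{x_i}(t),\qquad u(x)=\frac1L\int_0^LV(x-s,s)\,ds.$$
Then $u$ is continuous and $\|u\|\le C$. Convexity gives $D(x+t,V(x,t))\le\eta+2\gamma$ for $0\le t\le L$, and hence $D(x,u(x))\le\eta+2\gamma$.

For fixed $x$, the function $U(t)=\frac1L\int_0^LV(x-s,s+t)\,ds$ satisfies $\beta*U=U$ and $U(0)=u(x)$. The value $u(x+t)$ is given by the same integral taken over $[-t,L-t]$, so $|u(x+t)-U(t)|\le2C|t|/L$. Therefore
$$\|\beta*u-u\|\le\frac{2C}{L}\int|t\beta(t)|\,dt.$$
Since $\beta$ does not depend on $L$, the function $v=\beta*u\in A^n_{\lambda/2}$ has the required property when $L$ is large. ∎

In 4.6 and 4.7 we fix $f\in H^\infty(X)^n$ with $\delta\le|f|\le1$. An *$R$-solution at height $y$* is a tuple $g\in A^n$ such that $g(x)\in K_R(f(x,y))$ for all $x$.

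**4.6. Proposition.** *Given $R'>R\ge R_*$ and $\gamma>0$, there is $\theta>0$ with the following property. Let $0<y'<y$ and $0<\lambda\le\theta/y$, and let $g$ be an $R$-solution at height $y$. Then there are an $R'$-solution $g'$ at height $y'$ and $v\in A^n_{\lambda/2}$ such that $\|g'-g-v\|\le\gamma$.*

**Proof.** Take $\theta$ so small that $\eta:=13M_R\theta\le\frac12$. For each $x$, apply Lemma 4.4 to $F(t+is)=f(x+t,y'+s)$ and the function $t\mapsto g(x+t)$, with $d=y-y'$. The resulting functions $v_x$ are bounded by $2M_R+1$. Lemma 4.5, applied to
$$D(x,\xi)=\operatorname{dist}\big(g(x)+\xi,\,K_R(f(x,y'))\big),$$
gives $v\in A^n_{\lambda/2}$ such that $h=g+v$ is everywhere within $\eta$ of $K_R(f(x,y'))$.

It follows that $\|f^{y'}\cdot h-1\|\le\eta$. Thus $g'=h/(f^{y'}\cdot h)$ belongs to $A^n$, and
$$f^{y'}\cdot g'=1,\qquad\|g'-h\|\le2\eta(M_R+1).$$
With $p=f(x,y')$, we have
$$|g'(x)-c(p)|\le R|p|e^{|p|^2}+\eta(2M_R+3).$$
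Since $|p|e^{|p|^2}\ge\delta$, it suffices to choose $\theta$ so that also $\eta(2M_R+3)\le\min(\gamma,(R'-R)\delta)$. ∎

**4.7. Theorem.** *Suppose that there is an $R$-solution at some height, with $R\ge R_*$. Then there is $g\in H^\infty(X)^n$ with $f\cdot g=1$ and $\|g\|\le M_{2R}$.*

**Proof.** Let $g_0$ be an $R$-solution at height $y_0$. For $j\ge0$ put $R_j=(2-2^{-j})R$, and let $\theta_j$ be given by Proposition 4.6 for $R_j$, $R_{j+1}$ and $\gamma=2^{-j}$. Put $\lambda_0=\theta_0/y_0$ and $\lambda_j=2j$ for $j\ge1$. Choose $y_0>y_1>y_2>\cdots$ tending to zero, with $\lambda_jy_j\le\theta_j$.

The proposition yields $R_j$-solutions $g_j$ at heights $y_j$, and $v_j\in A^n_{\lambda_j/2}$, such that $\|g_{j+1}-g_j-v_j\|\le2^{-j}$. We have $\|g_j\|\le M_{2R}$, and hence $\|v_j\|\le2M_{2R}+1$. By (1),
$$\|P_y(g_{j+1}-g_j)\|\le2^{-j}+(2M_{2R}+1)e^{-jy}\qquad(j\ge1).$$
So $P_yg_j(x)$ converges uniformly on $X\times[\epsilon,\infty)$ for every $\epsilon>0$. The limit $g$ lies in $H^\infty(X)^n$ and has norm at most $M_{2R}$. Applying $P_y$ to $f^{y_j}\cdot g_j=1$ gives $f^{y+y_j}\cdot P_yg_j=1$. In the limit, $f\cdot g=1$. ∎

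**4.8. Corollary.** *Let $f\in H^\infty(X)^n$ satisfy $\delta\le|f|\le1$, and suppose that $f^y$ converges uniformly as $y\to\infty$. Then $f\cdot g=1$ for some $g\in H^\infty(X)^n$ with $\|g\|\le23\delta^{-4}$. In particular:*

*i) The corona theorem holds with this bound for every uniquely ergodic flow. It therefore holds for the bounded generalized analytic functions on every big disc, and for $H^\infty_{ap}$.*

*ii) For tuples $h\in H^\infty(\mathbf D)^n$ with $\delta\le|h|\le1$, solutions with this bound can be chosen to depend continuously on $h$ in the topology of locally uniform convergence.*

**Proof.** Cauchy's estimate gives $|f(x+t,y)-f(x,y)|\le|t|/y$, so the limit $f^\infty$ is constant on orbits. Hence $c(f^\infty)\in A^n$. For large $y$, the tuple $c(f^\infty)/(f^y\cdot c(f^\infty))$ lies in $A^n$ and is uniformly close to $c(f^y)$. It is therefore an $R_*$-solution at height $y$. Theorem 4.7 applies, and $M_{2R_*}=\delta^{-1}+8e\delta^{-4}\le23\delta^{-4}$.

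Part i) follows from Lemma 2.5 iii) and Remark 2.3. For ii), let $X$ be the set of all such $h$, which is compact by Montel's theorem. Give it the flow $(h+t)(z)=h(e^{it}z)$. The function $f(h,y)=h(e^{-y})$ belongs to $H^\infty(X)^n$ and converges uniformly to $h(0)$ as $y\to\infty$. If $g$ is the solution just obtained, then $e^{it-y}\mapsto g(h+t,y)$ is bounded and holomorphic on $\mathbf D\setminus\{0\}$. Its extension to $\mathbf D$ solves the equation for $h$, and depends continuously on $h$ by the maximum principle. ∎

We can now treat all flows.

**4.9. Theorem.** *Let $X$ be a flow on a compact Hausdorff space, and let $\mathcal B$ be either $A(X)$ or $H^\infty(X)$. A tuple $f\in\mathcal B^n$ is unimodular in $\mathcal B$ if and only if it satisfies Condition 4.1. The coronas of the two algebras are the same subset of $M_\infty$.*

**Proof.** Necessity is clear. Suppose that Condition 4.1 holds, and normalize so that $\delta\le|f|\le1$. By Lemma 2.6, applied to $f^1$, some $f^y$ is unimodular in $A$. Any $g\in A^n$ with $f^y\cdot g=1$ is an $R$-solution for large $R$. Theorem 4.7 then gives $g\in H^\infty(X)^n$ with $f\cdot g=1$. If $f\in A^n$, then
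$$f\cdot g^y=1+(f-P_yf)\cdot g^y$$
is invertible in $A$ for small $y$, so $f$ is unimodular in $A$.

Let $Z$ be the union of $M_\infty$ and the closure of the evaluations in the maximal ideal space of $\mathcal B$. Suppose that a character $\psi$ lies outside the compact set $Z$. Then there is a tuple $f$ with $\psi(f)=0$ that has no zero on $Z$. This tuple satisfies Condition 4.1, a contradiction. So both coronas lie in $M_\infty$.

Finally, let $\varphi\in M_\infty$. If evaluations at $(x_i,y_i)$ converge to $\varphi$ on $A$, then evaluations at $(x_i,y_i+1)$ converge to $\varphi$ on $H^\infty(X)$, because $f(x,y+1)=P_yf^1(x)$. The converse follows by restriction to $A$. ∎

**4.10. Corollary.**

*i) If $X$ has only finitely many ergodic probability measures, the corona is empty.*

*ii) For the smooth minimal flow $X_n$, the corona is*
$$\{a\in\overline{\mathbf D}^n:\ |a_j|<1\text{ for at least two indices }j\}.$$
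*For $n\ge2$, the polydisc $\mathbf D^n$ is thus an open subset of the maximal ideal space of $A(X_n)$, and every function in $A(X_n)$ is holomorphic on it.*

**Proof.** i) By Lemma 2.5, each ergodic measure defines a character that is a limit of evaluations. By the Krein–Milman theorem, every $\varphi\in M_\infty$ is a convex combination of these finitely many characters. Distinct characters are linearly independent, so $\varphi$ is one of them. Now apply Theorem 4.9.

ii) Combine Theorems 3.5 and 4.9, and note that the corona is open by definition. ∎
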